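\documentclass[10pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\dx}{\mathrm dx}
\newcommand{\dy}{\mathrm dy}
\newcommand{\dv}{\mathrm dv}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ov}{\overline}
\newcommand{\bq}{\begin{equation}}
\newcommand{\eq}{\end{equation}}
\newcommand{\bF}{\mathbf F}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
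\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calT}{\mathcal T}
\newcommand{\calV}{\mathcal V}
\newcommand{\calW}{\mathcal W}

\title[Strong shock profiles for BGK equations]{Shock profiles of arbitrary strength and their precursors for the BGK and ellipsoidal BGK equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\allowdisplaybreaks

\begin{abstract}
We prove that the Bhatnagar--Gross--Krook equation has a positive planar shock profile at every Mach number greater than one. The same holds for the ellipsoidal model at every Prandtl number in $[\frac23,\infty)$, and the collision frequency may be any positive continuous function of the density and the temperature. To our knowledge, this is the first existence result for these equations that does not restrict the strength of the shock. We also determine how fast the profile approaches its upstream state: the distance is $\exp(-(\beta+o(1))|x|^{2/3})$, where $\beta$ is explicit in terms of the highest temperature in the shock. The main difficulty is that the conserved fluxes control only the normal pressure, so that a priori the gas may become arbitrarily hot in the transverse directions, or arbitrarily cold and dense. We show that the full pressure is bounded by a power of the logarithm of the maximal density, and that the energy flux forces any cold dense layer to produce too much entropy. These estimates are uniform in the length of a slab, and a degree argument then produces the profile.
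\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The shock profile problem}

In the Euler equations a shock is a discontinuity. In kinetic theory it should be a continuous transition between two Maxwellians. We study this transition for the relaxation model of Bhatnagar, Gross, and Krook \cite{BGK54} and for its ellipsoidal extension by Holway \cite{Hol66}, with no assumption on the size of the jump.

Let $x\in\R$ and $v=(v_1,\ov v)\in\R\times\R^2$. In the frame of the shock, the problem reads
\bq\label{eq/ bgk}
\begin{cases}
v_1\p_xf=\lambda(\rho,\theta)(G[f]-f), & (x,v)\in\R\times\R^3,\\
f(x,\cdot)\to M_\pm, & x\to\pm\infty.
\end{cases}
\eq
We look for $f$ invariant under rotations of $\ov v$. Its density, bulk velocity, normal and transverse temperatures, and temperature are given by
\[
\rho=\int f\,\dv,\quad \rho u=\int v_1f\,\dv,\quad \rho\theta_1=\int(v_1-u)^2f\,\dv,\quad 2\rho\theta_2=\int|\ov v|^2f\,\dv,\quad 3\theta=\theta_1+2\theta_2,
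\]
and $p=\rho\theta$ is the pressure. For $W=(\rho,u,T_1,T_2)$ in $\calW:=(0,\infty)\times\R\times(0,\infty)^2$, let
\[
G_W(v):=\frac{\rho}{(2\pi)^{\frac32}T_1^{\frac12}T_2}\exp\Big(-\frac{(v_1-u)^2}{2T_1}-\frac{|\ov v|^2}{2T_2}\Big).
\]
Given a parameter $b\in[-\frac12,1)$, the relaxation target is
\bq\label{eq/ W}
G[f]:=G_{W[f]},\quad W[f]:=(\rho,u,T_1,T_2),\quad T_i:=(1-b)\theta+b\theta_i.
\eq
For $U=(\rho,u,\theta)$ we write $M_U:=G_{(\rho,u,\theta,\theta)}$, and $M[f]$ is the Maxwellian with the same $U$ as $f$.

Since $G[f]$ and $f$ carry the same mass, momentum, and energy, the fluxes
\[
\bF[f]=(j,P,E):=\int v_1(1,v_1,|v|^2)f\,\dv
\]
of a solution do not depend on $x$. The end states $M_\pm=M_{U_\pm}$ must therefore obey the Rankine--Hugoniot relation $\bF[M_-]=\bF[M_+]$.

\subsection{The Prandtl number and the collision frequency}

The choice $b=0$ gives $G[f]=M[f]$, which is the original BGK model. In general the Prandtl number is $1/(1-b)$. The value $\frac23$ appropriate to a monatomic gas corresponds to the endpoint $b=-\frac12$. From
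\[
3T_1=(1+2b)\theta_1+2(1-b)\theta_2,\quad 3T_2=(1-b)\theta_1+(2+b)\theta_2
\]
we obtain, with constants depending only on $b$,
\bq\label{eq/ T comp}
T_1+2T_2=3\theta,\quad T_1\ge c\theta_2,\quad T_2\ge c\theta,\quad T_2\le\theta_1+CT_1.
\eq
At the endpoint $T_1=\theta_2$ need not be comparable to $\theta$, and this degeneracy has to be excluded along the solution.

The collision frequency $\lambda$ only affects the spatial scale. Suppose that $f(s,v)$ solves \eqref{eq/ bgk} with $\lambda=1$, and that $\rho,\theta$ are continuous and bounded above and away from zero. Then
\bq\label{eq/ rescale}
x(s):=\int_0^s\frac{\dd s'}{\lambda(\rho(s'),\theta(s'))}
\eq
is a $C^1$ bi-Lipschitz change of variable which turns $f$ into a solution with frequency $\lambda$. This covers the usual laws $\lambda=\rho\theta^{1-\omega}$.

\subsection{Previous results and the large-amplitude problem}

For the Navier--Stokes--Fourier equations, Gilbarg \cite{Gil51} obtained profiles of every strength by a phase plane analysis. For kinetic equations with continuous velocities the phase space is infinite-dimensional, and the evolution in $x$ is ill posed in both directions. Caflisch and Nicolaenko \cite{CN82} constructed weak shocks of the Boltzmann equation, and Liu and Yu \cite{LY04} proved their positivity. Other constructions were given in \cite{MZ09,PZ18}, and weak shocks of the Landau equation were obtained in \cite{ABN24}. All these works perturb a constant state.

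Profiles of large amplitude are known for simpler kinetic models. Examples are the Broadwell model \cite{Caf79}, the Perthame--Tadmor model treated by Golse \cite{Gol98}, and BGK models of scalar conservation laws \cite{CS06}. For a BGK model of isothermal gas dynamics, Cuesta and Schmeiser \cite{CS07} constructed weak shocks. The scalar models have a comparison principle, which \eqref{eq/ bgk} lacks.

For the BGK equation itself, strong shocks have been computed since the work of Liepmann, Narasimha, and Chahine \cite{LNC62}. Formal analyses \cite{Lyu61,Nar68} predict that the tails are not exponential. The free path of a particle is proportional to its speed, so fast particles from the hot side travel far upstream and form a precursor of size $\exp(-c|x|^{2/3})$. On the rigorous side, stationary solutions in a bounded slab were constructed in \cite{Uka92,BY16}. To extract a shock from slab solutions one needs estimates independent of the length, exact control of the fluxes, and a mechanism which prevents the limit from being constant. We supply these three ingredients.

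\subsection{Main results}

Set $\la v\ra:=(1+|v|^2)^{\frac12}$. Our only assumption on the upstream state is that it is supersonic:
\bq\label{eq/ super}
\rho_->0,\quad\theta_->0,\quad u_->\sqrt{\tfrac53\theta_-}.
\eq
There is then exactly one $U_+\ne U_-$ with $\bF[M_+]=\bF[M_-]$, and $\theta_+>\theta_-$; see Lemma \ref{lem/ ends}.

\begin{definition}
A \emph{shock profile} is a function $f$ on $\R\times\{v_1\ne0\}$, invariant under rotations of $\ov v$ and of class $C^1$ in $x$, such that
\bq\label{eq/ gauss}
c\,e^{-C|v|^2}\le f(x,v)\le Ce^{-c|v|^2}
\eq
for some $c,C>0$, the equation in \eqref{eq/ bgk} holds pointwise, and the limits in \eqref{eq/ bgk} hold in $L^1(\R^3)$.
\end{definition}

\begin{theorem}\label{thm1}
Let $b\in[-\frac12,1)$, let $\lambda:(0,\infty)^2\to(0,\infty)$ be continuous, and assume \eqref{eq/ super}. Then \eqref{eq/ bgk} has a shock profile.
\end{theorem}

\begin{theorem}\label{thm2}
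Under the same assumptions, let $f$ be any shock profile, and set
\[
T_*:=\sup_{x\in\R}T_1(x)\in[\theta_+,\infty),\quad \beta_\pm:=\frac32\Big(\frac{\lambda(\rho_\pm,\theta_\pm)^2}{T_*}\Big)^{\frac13}.
\]
Then, for every $m\ge0$,
\begin{align}
\lim_{x\to-\infty}|x|^{-\frac23}\log\int\la v\ra^m|f(x,v)-M_-(v)|\,\dv&=-\beta_-,\label{eq/ up}\\
\limsup_{x\to+\infty}|x|^{-\frac23}\log\int\la v\ra^m|f(x,v)-M_+(v)|\,\dv&\le-\beta_+.\label{eq/ down}
\end{align}
\end{theorem}

\begin{remark}
For $b=0$, the number $T_*$ is the supremum of the temperature across the shock. Thus the upstream decay rate is not determined by the linearization at $M_-$. We do not prove uniqueness, monotonicity, or stability of the profile.
\end{remark}

\subsection{Main ideas of the proof}

We take $\lambda=1$ and solve the equation in a slab $[0,L]$. The incoming distribution is $M_-$ at $x=0$ and $aM_-$ at $x=L$, where $a\ge1$. The downstream state $M_+$ is not prescribed anywhere; it emerges in the limit.

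\subsubsection{From the normal pressure to the full pressure}

Conservation of momentum bounds $\int v_1^2f\,\dv$. A collision emits comparable amounts of normal and transverse energy, so this bound controls the transverse energy of all particles except the grazing ones. Choi and Song \cite{CS26} used this property of the Maxwellian, in space-time integrated form, to bound the thermal energy for the time-dependent BGK equation in a slab. We need a pointwise bound. The grazing particles give a small contribution for each dyadic range of temperatures, and summing over these ranges yields
\[
\max p\le C\log^7(e+\max p+\max\rho).
\]

\subsubsection{Exclusion of cold layers}

The flux $\int v_1|v-ue_1|^2f\,\dv$ is at least $E-P^2/j$, which is positive for fluxes near those of $M_-$. Hence particles that are fast relative to the gas are present at every point. Where the gas is cold they are far from equilibrium, and the entropy production dominates the density up to logarithms. The mild formula then bounds $\max\rho$ by a power of its own logarithm.

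\subsubsection{Selection of the shock}

Let $H(x)$ be the flux of entropy relative to $M_-$. It is nonincreasing, and $H(0)\le0$. Continuation in $a$ gives a solution with $H(0)=-\delta$ for each small $\delta>0$, and its fluxes are within $C\sqrt\delta$ of $\bF[M_-]$. The relative entropy flux of a Maxwellian near $M_-$ is nonnegative, because $M_-$ is supersonic. Far from the wall the solution must therefore be close to $M_+$. Letting $L\to\infty$ and then $\delta\to0$ isolates the transition.

\subsubsection{The precursor}

Near an end state, the moments solve a convolution system. Its symbol vanishes at frequency zero, and adding the flux constraints removes this degeneracy. A weighted Wiener lemma gives the upper bounds. The matching lower bound comes from particles of speed $(T_*|x|)^{1/3}$ emitted in the hottest part of the shock.

Section \ref{sec/ slab} introduces the entropy flux and the slab problem. The uniform estimates are proved in Section \ref{sec/ est}. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec/ constr} and \ref{sec/ tails}, respectively. Appendix \ref{app/ ent} contains the entropy production inequality.

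\section{Entropy flux and the slab problem}\label{sec/ slab}

By \eqref{eq/ rescale}, it suffices to prove Theorem \ref{thm1} for $\lambda=1$, which we assume from now on. In Sections \ref{sec/ slab} and \ref{sec/ est}, the constants $c,C>0$ depend only on $b$ and $U_-$ unless we say otherwise.

We use the notation
\[
h(f|g):=f\log\frac fg-f+g,\quad H[f]:=\int v_1h(f|M_-)\,\dv,\quad D[f]:=\int(f-G[f])\log f\,\dv.
\]
We recall the elementary inequalities, valid for $t\ge0$,
\bq\label{eq/ young}
(\sqrt f-\sqrt g)^2\le h(f|g),\quad tf\le h(f|g)+g(e^t-1),\quad t|f-g|\le h(f|g)+g(e^t-1-t).
\eq
By Lemma \ref{lem/ ent},
\bq\label{eq/ coerc}
D[f]\ge c\int h(f|M[f])\,\dv.
\eq

\subsection{The end states}

Let $\calN:=\operatorname{span}\{1,v_1,|v|^2\}$. The following facts are classical.

\begin{lemma}\label{lem/ ends}
Assume \eqref{eq/ super}.
\begin{enumerate}
\item[(i)] The equation $\bF[M_U]=\bF[M_-]$ has exactly two solutions $U_-$ and $U_+$. They satisfy $\theta_+>\theta_-$ and $\sigma:=-H[M_+]>0$.
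\item[(ii)] The forms $(\varphi,\psi)\mapsto\int v_1\varphi\psi M_\pm\,\dv$ are nondegenerate on $\calN$.
\item[(iii)] $H[M_U]\ge0$ for all $U$ close to $U_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(j,P,E)=\bF[M_-]$. The flux relations are equivalent to
\[
\rho=\frac ju,\quad\theta=\theta(u):=\frac{u(P-ju)}j,\quad E=5Pu-4ju^2,\quad 0<u<\frac Pj.
\]
Put $u_*:=\frac{5P}{8j}$. The inequality $u^2>\frac53\theta(u)$ means $u>u_*$. Hence the two roots are $u_\mp=u_*\pm t$ with $0<t<\frac{3P}{8j}$. In particular, $0<u_+<(\frac53\theta_+)^{1/2}$. The parabola $\theta(u)$ has its maximum at $\frac P{2j}<u_*$, so $\theta(u_*-\tau)>\theta(u_*+\tau)$ for $0<\tau\le t$. This gives $\theta_+>\theta_-$. The specific entropy $s=\log(\theta^{3/2}/\rho)$ satisfies $s'(u)=4(u_*-u)/\theta(u)$. Since $\log M_-\in\calN$, we obtain
\[
\sigma=j(s_+-s_-)=4j\int_0^t\tau\Big(\frac1{\theta(u_*+\tau)}-\frac1{\theta(u_*-\tau)}\Big)\dd\tau>0.
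\]

In the basis $1$, $(v_1-u)/\sqrt\theta$, $(|v-ue_1|^2-3\theta)/(\sqrt6\,\theta)$ of $\calN$, the form $\int v_1\varphi\psi M_U\,\dv$ has the matrix
\[
\rho uI+\rho\sqrt\theta\begin{pmatrix}0&1&0\\1&0&\sqrt{2/3}\\0&\sqrt{2/3}&0\end{pmatrix}.
\]
Its eigenvalues are $\rho u$ and $\rho(u\pm(\frac53\theta)^{1/2})$. This proves (ii), and shows that the form is positive definite at $U_-$. Writing $M_U=M_-e^\varphi$ with $\varphi\in\calN$ small, we have $H[M_U]=\frac12\int v_1\varphi^2M_-\,\dv+O(\|\varphi\|^3)$, which gives (iii).
\end{proof}

\subsection{Solutions in a slab}

For $v_1\ne0$, consider the probability density
\[
k_{v_1}(z):=\frac1{|v_1|}e^{-z/v_1}\one_{\{z/v_1>0\}}.
\]
Let $L>0$, $a\ge1$, and $W\in C([0,L];\calW)$. We extend $W$ by $W_-:=(\rho_-,u_-,\theta_-,\theta_-)$ on $(-\infty,0)$ and by $(a\rho_-,u_-,\theta_-,\theta_-)$ on $(L,\infty)$. Then
\bq\label{eq/ mild}
f(x,v):=\int_\R k_{v_1}(x-y)G_{W(y)}(v)\,\dy
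\eq
solves $v_1\p_xf=G_W-f$ on $[0,L]$, with
\bq\label{eq/ bc}
f(0,v)=M_-(v)\quad(v_1>0),\qquad f(L,v)=aM_-(v)\quad(v_1<0).
\eq

\begin{definition}
The function \eqref{eq/ mild} is a \emph{slab solution} if $W=W[f]$ on $[0,L]$.
\end{definition}

For each $v$, formula \eqref{eq/ mild} is an average of Gaussians. Hence \eqref{eq/ gauss} holds, with constants depending only on a compact subset of $\calW$ which contains the range of the extended $W$. The equation gives $|f(x,v)-f(x',v)|\le Ce^{-c|v|^2}\min\{1,|x-x'|/|v_1|\}$. Thus, with the same dependence of the constant,
\bq\label{eq/ holder}
\int\la v\ra^3|f(x,v)-f(x',v)|\,\dv\le C|x-x'|^{\frac12}.
\eq

These bounds justify the usual computations for a slab solution. Its fluxes are constant, and $H(x):=H[f(x)]$ and $D(x):=D[f(x)]$ satisfy
\bq\label{eq/ H}
H'=-D\le0.
\eq
By \eqref{eq/ bc},
\bq\label{eq/ H bdy}
H(0)=-\int_{v_1<0}|v_1|h(f(0)|M_-)\,\dv\le0,\quad H(L)\ge-h(a|1)\int_{v_1<0}|v_1|M_-\,\dv.
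\eq
The single number $H(0)$ controls the fluxes and the total entropy production.

\begin{lemma}\label{lem/ flux}
There are $\delta_0>0$ and $a_*\ge1$, independent of $L$, such that every slab solution with $|H(0)|\le\delta_0$ satisfies
\bq\label{eq/ flux close}
|\bF[f]-\bF[M_-]|\le C|H(0)|^{\frac12},
\eq
as well as
\bq\label{eq/ basic}
c\le j,P\le C,\quad E-\frac{P^2}j\ge c_0,\quad a\le a_*,\quad\int_0^LD\,\dx\le C.
\eq
Here $c_0>0$ depends only on $U_-$.
\end{lemma}

\begin{proof}
Apply the last inequality in \eqref{eq/ young} with $t=\eta\la v\ra^2$. For all sufficiently small $\eta>0$, it gives
\[
\int_{v_1<0}|v_1|\la v\ra^2|f(0)-M_-|\,\dv\le\frac{|H(0)|}\eta+C\eta.
\]
Optimizing in $\eta$ proves \eqref{eq/ flux close}. For $M_-$ we have $E-P^2/j=\rho_-\theta_-(3u_-^2-\theta_-)/u_->0$. The first two bounds in \eqref{eq/ basic} therefore hold when $\delta_0$ is small. Evaluating $P$ at $x=L$ gives $a\int_{v_1<0}v_1^2M_-\,\dv\le P\le C$. The last bound follows from \eqref{eq/ H} and \eqref{eq/ H bdy}.
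\end{proof}

\section{Estimates independent of the length of the slab}\label{sec/ est}

Throughout this section, $f$ is a slab solution with $|H(0)|\le\delta_0$. Since $\rho u=j$ and $\rho u^2+\rho\theta_1=P$, we have
\bq\label{eq/ easy}
0<u\le C,\quad\rho\ge c,\quad\rho u^2+\rho\theta_1\le C\quad\text{on }[0,L].
\eq
We must bound the finite quantities
\[
S:=1+\max_{[0,L]}p,\quad Z:=\max_{[0,L]}\rho,\quad\Lambda:=e+S+Z,\quad\ell:=\log\Lambda.
\]
Note that $T_1,T_2\le CS$ and $\rho\le C\Lambda$ on all of $\R$. More generally, every pointwise bound on $W$ below also holds outside $[0,L]$, because $a\le a_*$. We put $D=0$ there.

Let
\[
\gamma_y(v_1):=\int_{\R^2}G_{W(y)}\,\dd\ov v=\frac{\rho(y)}{\sqrt{2\pi T_1(y)}}\exp\Big(-\frac{(v_1-u(y))^2}{2T_1(y)}\Big).
\]
Integrating \eqref{eq/ mild} in $v$ gives, for $x\in[0,L]$,
\bq\label{eq/ marg}
\begin{pmatrix}\rho(x)\\P\\(\rho\theta_2)(x)\end{pmatrix}=\iint_{\R\times\R}k_{v_1}(x-y)\gamma_y(v_1)\begin{pmatrix}1\\v_1^2\\T_2(y)\end{pmatrix}\dy\,\dv_1.
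\eq
We shall use the bound
\bq\label{eq/ tail}
\gamma_y(v_1)\le\frac{C\Lambda}{|v_1|}\exp\Big(-\frac{v_1^2}{16T_1(y)}\Big)\quad\text{for }|v_1|\ge2u(y),
\eq
which requires no lower bound on $T_1$. Slow particles will be estimated through the identity
\bq\label{eq/ E1}
\int_{|v_1|<w}k_{v_1}(z)\,\dv_1=\calE\Big(\frac{|z|}w\Big),\quad\calE(s):=\int_0^1e^{-s/t}\frac{\dd t}t.
\eq
The function $\calE$ is decreasing. By Minkowski's inequality, it belongs to $L^1(0,\infty)\cap L^2(0,\infty)$.

\subsection{Consequences of the energy flux}

We first show that the energy flux keeps the pressure from vanishing, and that it penalizes large densities.

\begin{lemma}\label{lem/ fast}
Let $R:=C_1\sqrt{S\ell}$, where $C_1\ge1$ is a sufficiently large constant. Then
\bq\label{eq/ fast}
p\ge\frac cR,\quad\rho\le CRS(D+S^2)\quad\text{on }[0,L].
\eq
\end{lemma}

\begin{proof}
Fix $x$ and write $\xi:=v-u(x)e_1$. By \eqref{eq/ basic},
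\[
\int v_1|\xi|^2f\,\dv=E-2uP+u^2j\ge E-\frac{P^2}j\ge c_0.
\]
Since $k_{v_1}$ has integral one, \eqref{eq/ mild} and \eqref{eq/ tail} give
\[
\int_{|v_1|>R}|v_1||\xi|^2f\,\dv\le C\Lambda\int_{|v_1|>R}(v_1^2+S)e^{-cv_1^2/S}\,\dv_1\le C\Lambda^3e^{-cC_1^2\ell/2}\le\frac{c_0}4
\]
if $C_1$ is large. The Cauchy--Schwarz inequality gives
\[
\int_{|\xi|<r}|v_1||\xi|^2f\,\dv\le r\sqrt{3PS}\le\frac{c_0}4
\]
for $r:=c_1S^{-1/2}$ with $c_1$ small. Consequently,
\bq\label{eq/ fast energy}
3p\ge\int_{|\xi|\ge r}|\xi|^2f\,\dv\ge\frac{c_0}{2R}.
\eq
This is the first assertion.

Next apply the second inequality in \eqref{eq/ young} with $g=M[f]$ and $t=\frac{|\xi|^2}{4\theta}\one_{\{|\xi|\ge r\}}$. Chebyshev's inequality for a Gaussian of variance $2\theta$ yields
\[
\int_{|\xi|\ge r}M[f]e^{|\xi|^2/4\theta}\,\dv\le\frac{C\rho\theta}{r^2}\le CS^2.
\]
Together with \eqref{eq/ coerc} and \eqref{eq/ fast energy}, this shows $\frac1{R\theta}\le C(D+S^2)$. The second assertion follows from $\rho\le S/\theta$.
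\end{proof}

The next lemma handles the degeneracy at $b=-\frac12$.

\begin{lemma}\label{lem/ aniso}
Let $A:=C_2R\ell$, where $C_2\ge1$ is a sufficiently large constant. Then
\bq\label{eq/ aniso}
\rho T_1\ge\frac cA,\quad T_2\le CAT_1,\quad c\Lambda^{-3}\le T_1\le C\Lambda.
\eq
\end{lemma}

\begin{proof}
By \eqref{eq/ easy}, \eqref{eq/ fast}, and \eqref{eq/ T comp}, we have $u^2\le C/\rho\le CRT_2$ and $T_1\le CT_2\le CS$. If $C_2$ is large and $v_1^2>AT_2(y)$, then $|v_1|\ge2u(y)$, and \eqref{eq/ tail} applies. Thus, for all $y$ and $v_1$,
\[
v_1^2\gamma_y(v_1)\le AT_2(y)\gamma_y(v_1)+C\Lambda e^{-cA}|v_1|e^{-cv_1^2/S}.
\]
Inserting this into \eqref{eq/ marg} gives $P\le A\rho\theta_2+C\Lambda^2e^{-cA}$. The last term is at most $P/2$ when $C_2$ is large. Hence $\rho T_1\ge c\rho\theta_2\ge c/A$. It follows from \eqref{eq/ easy} that $\theta_1\le CAT_1$, and \eqref{eq/ T comp} gives the second bound. The third follows from $\rho\le C\Lambda$, $A\le C\Lambda^2$, and $T_1\le CS$.
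\end{proof}

\subsection{Control of the full pressure}

We now pass from the momentum flux to the pressure, at the cost of a logarithm.

\begin{lemma}\label{lem/ press}
We have $S\le C\ell^7$.
\end{lemma}

\begin{proof}
Fix $x\in[0,L]$ and $\e\in(0,1)$. We split the integral for $\rho\theta_2$ in \eqref{eq/ marg} into two regions.

Where $v_1^2\ge\e^2T_1(y)$, Lemma \ref{lem/ aniso} gives $T_2(y)\le CA\e^{-2}v_1^2$. By the second row of \eqref{eq/ marg}, this region contributes at most $CA\e^{-2}P$.

Where $v_1^2<\e^2T_1(y)$, we use $T_2\gamma_y\le CST_1^{-1/2}$ and \eqref{eq/ E1}. This region contributes at most
\[
CS\int_\R\frac1{\sqrt{T_1(y)}}\,\calE\Big(\frac{|x-y|}{\e\sqrt{T_1(y)}}\Big)\dy.
\]
On $\{4^n\le T_1<4^{n+1}\}$ the integrand is at most $2^{-n}\calE(2^{-n-1}|x-y|/\e)$, whose integral over $\R$ is at most $C\e$. By \eqref{eq/ aniso}, no more than $C\ell$ integers $n$ occur.

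Since $3p\le P+2\rho\theta_2$, we conclude that $S\le CA\e^{-2}+C\e\ell S$. Choose $\e=c/\ell$ with $c$ small. Then
\[
S\le CA\ell^2\le CS^{\frac12}\ell^{\frac72},
\]
which is the claim.
\end{proof}

\subsection{Control of the density}

\begin{proposition}\label{prop/ bounds}
There is a compact set $\calK\subset\calW$, depending only on $b$ and $U_-$, such that every slab solution with $|H(0)|\le\delta_0$ satisfies $W(x)\in\calK$ for all $x\in\R$.
\end{proposition}

\begin{proof}
Lemma \ref{lem/ press} gives $R,A\le C\ell^5$. Lemmas \ref{lem/ fast} and \ref{lem/ aniso} therefore become
\bq\label{eq/ polylog}
\rho\le C\ell^{25}(1+D),\quad\gamma_y(v_1)\le\frac{\rho(y)}{\sqrt{T_1(y)}}\le C\ell^3\rho(y)^{\frac32}.
\eq
Choose $x$ with $\rho(x)=Z$, and set $w:=(2P/Z)^{1/2}\le C$. Particles with $|v_1|\ge w$ contribute at most $P/w^2=Z/2$ to $\rho(x)$. By \eqref{eq/ marg}, \eqref{eq/ E1}, and \eqref{eq/ polylog},
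\[
Z\le C\ell^3\int_\R\rho(y)^{\frac32}\,\calE\Big(\frac{|x-y|}w\Big)\dy.
\]
The part of the integral over $\{D\le1\}$ is at most $C\ell^{38}$. On $\{D>1\}$, the bound on the total entropy production in \eqref{eq/ basic} gives
\[
\int_{\{D>1\}}\rho^3\,\dy\le C\ell^{25}Z^2\int_0^LD\,\dy\le C\ell^{25}Z^2.
\]
By the Cauchy--Schwarz inequality, this part is at most $C\ell^{13}Zw^{1/2}\le C\ell^{13}Z^{3/4}$. Hence
\[
Z\le C\ell^{41}+C\ell^{16}Z^{\frac34},
\]
so that $Z\le C\ell^{64}$. With Lemma \ref{lem/ press}, we arrive at $\Lambda\le C(\log\Lambda)^{64}$. Therefore $\Lambda\le C$. Now \eqref{eq/ easy}, \eqref{eq/ aniso}, and $T_1\le CT_2$ confine $W$ to a compact subset of $\calW$.
\end{proof}

\section{Construction of the shock profile}\label{sec/ constr}

\subsection{Slab solutions with prescribed entropy flux}

We use the homotopy invariance of the Leray--Schauder degree \cite{LS34} in the following form. Let $X$ be a Banach space, and let $\calV$ be a bounded, relatively open subset of $X\times[a_0,a_1]$, with sections $\calV_a$. Let $(W,a)\mapsto\calT_a(W)\in X$ be continuous and compact on $\ov\calV$, with $\calT_a(W)\ne W$ on the relative boundary of $\calV$. Then $\deg(I-\calT_a,\calV_a,0)$ does not depend on $a$.

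\begin{proposition}\label{prop/ degree}
For every $L>0$ and $\delta\in(0,\delta_0]$, there are $a\in[1,a_*]$ and a slab solution with $H(0)=-\delta$.
\end{proposition}

\begin{proof}
Let $X:=C([0,L];\R^4)$. Fix an open neighborhood of $\calK\cup\{W_-\}$ with compact closure in $\calW$, and let $\calO\subset X$ be the bounded open set of functions with values in it. For $W\in\ov\calO$ and $a\in[1,a_*+1]$, define $f$ by \eqref{eq/ mild}, and put
\[
\calT_a(W):=W[f],\quad d(W,a):=-H[f(0)]\ge0.
\]
Both maps are continuous by dominated convergence. The first is compact by \eqref{eq/ gauss} and \eqref{eq/ holder}, and its fixed points are slab solutions.

We compute the degree at $a=1$. For $\kappa\in(0,1]$, replace $k_{v_1}$ by $k_{v_1/\kappa}$ in \eqref{eq/ mild}, so that $v_1\p_xf=\kappa(G_W-f)$. The bounds \eqref{eq/ gauss} and \eqref{eq/ holder} are uniform in $\kappa$, and
\[
|f-M_-|\le Ce^{-c|v|^2}\min\{1,\kappa L/|v_1|\}.
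\]
We thus obtain a compact homotopy from $\calT_1$ to the constant map $W_-$ at $\kappa=0$. At a fixed point with $\kappa>0$ we have $H'=-\kappa D$, while \eqref{eq/ H bdy} gives $H(0)\le0\le H(L)$. Hence $D=0$. By \eqref{eq/ coerc}, $f=M[f]=G[f]$, so $f$ is independent of $x$ and equals $M_-$. Thus $W_-$ is the only fixed point along the homotopy, and
\[
\deg(I-\calT_1,\calO,0)=1.
\]

Suppose that no fixed point satisfies $d(W,a)=\delta$, and let
\[
\calV:=\{(W,a)\in\calO\times[1,a_*+1]:d(W,a)<\delta\}.
\]
A fixed point in $\ov\calV$ has $d\le\delta$, hence $d<\delta$, and it lies in $\calO$ by Proposition \ref{prop/ bounds}. So there is none on the relative boundary of $\calV$. By excision, the degree on $\calV_1$ is one. By Lemma \ref{lem/ flux}, there is no fixed point in $\calV_{a_*+1}$, so the degree there is zero. This contradicts homotopy invariance.
\end{proof}

\subsection{Passage to the limit}

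We first record two consequences of the uniform bounds. By Proposition \ref{prop/ bounds}, the slab solutions with $|H(0)|\le\delta_0$ satisfy \eqref{eq/ gauss} and \eqref{eq/ holder} with common constants. Given a sequence of their translates, the Arzel\`a--Ascoli theorem provides a subsequence along which $W$ converges locally uniformly on the limiting interval. By \eqref{eq/ mild}, $f(x,v)$ then converges for each $x$ and each $v$ with $v_1\ne0$. Dominated convergence applies to $W[f]$, $\bF[f]$, $H$, and $D$. Thus the limit solves the equation and has the same bounds. The same reasoning applies to sequences of such limits.

The second consequence concerns the behavior at infinity.

\begin{lemma}\label{lem/ omega}
Let $f$ solve $v_1\p_xf=G[f]-f$ on a half-line and satisfy \eqref{eq/ gauss}. Then $H$ has a limit $H_\infty$ at the infinite end. Every sequence $x_n$ tending to this end has a subsequence along which $f(x_n)\to M_U$ in $L^1(\R^3)$, for some $U$ with
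\[
\bF[M_U]=\bF[f],\quad H[M_U]=H_\infty.
\]
\end{lemma}

\begin{proof}
By \eqref{eq/ gauss}, $W[f]$ stays in a compact subset of $\calW$, and \eqref{eq/ holder} holds. The function $H$ is bounded and monotone, so it has a limit and $D$ is integrable. By \eqref{eq/ young} and \eqref{eq/ coerc},
\[
\|f(x)-M[f(x)]\|_{L^1}^2\le CD(x).
\]
The left-hand side is uniformly continuous in $x$, and hence tends to zero. Choose a subsequence along which the moments of $f(x_n)$ converge, and a further one along which $f(x_n)$ converges almost everywhere. The two identities follow by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $\delta\in(0,\delta_0]$ and let $L\to\infty$ in Proposition \ref{prop/ degree}. We obtain a solution $f^\delta$ on $[0,\infty)$, with incoming distribution $M_-$, such that
\[
H^\delta(0)=-\delta,\quad|\bF[f^\delta]-\bF[M_-]|\le C\sqrt\delta.
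\]
Lemma \ref{lem/ omega} gives a state $U^\delta$, in a compact set independent of $\delta$, with
\[
\bF[M_{U^\delta}]=\bF[f^\delta],\quad H[M_{U^\delta}]=H^\delta(\infty)\le-\delta<0.
\]
By Lemma \ref{lem/ ends}(i), the only possible accumulation points of $U^\delta$ as $\delta\to0$ are $U_-$ and $U_+$. Lemma \ref{lem/ ends}(iii) excludes $U_-$. Therefore $H^\delta(\infty)\to-\sigma$. For small $\delta$ we may thus choose $x_\delta>0$ with $H^\delta(x_\delta)=-\sigma/2$.

Let $f$ be the limit of $f^\delta(x_\delta+\cdot)$ along a sequence $\delta\to0$ for which $x_\delta\to x_0\in[0,\infty]$. If $x_0=\infty$, then $f$ is defined on $\R$. If $x_0<\infty$, the first identity in \eqref{eq/ H bdy} shows that $f(-x_0)=M_-$, and we extend $f$ by $M_-$ to the left. In both cases $f$ solves the equation on $\R$, satisfies \eqref{eq/ gauss}, and has
\[
\bF[f]=\bF[M_-],\quad H(0)=-\frac\sigma2.
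\]
By Lemmas \ref{lem/ omega} and \ref{lem/ ends}(i), the limits $H(\pm\infty)$ belong to $\{0,-\sigma\}$. Since $H$ is nonincreasing, $H(-\infty)=0$ and $H(+\infty)=-\sigma$. Lemma \ref{lem/ omega} now identifies every subsequential limit, and $f(x)\to M_\pm$ in $L^1(\R^3)$ as $x\to\pm\infty$.
\end{proof}

\section{The tails of the profile}\label{sec/ tails}

Let $f$ be any shock profile. Constants may now depend on $f$. The change of variable \eqref{eq/ rescale} satisfies $s/x\to\lambda(\rho_\pm,\theta_\pm)$ as $x\to\pm\infty$. It is therefore enough to prove Theorem \ref{thm2} for $\lambda=1$, in which case
\[
\beta_\pm=\beta_*:=\tfrac32T_*^{-\frac13}.
\]
Since $f$ is bounded, it is given by \eqref{eq/ mild} on all of $\R$, with $W=W[f]$.

\subsection{The upper bound}

We use the weighted Wiener lemma of Gelfand, Raikov, and Shilov \cite{GRS64}. Let $\omega\ge1$ be continuous on $\R$, with $\omega(x+y)\le\omega(x)\omega(y)$ and $\log\omega(x)=o(|x|)$. Let $K\in L^1(\R,\omega\,\dx)$ be matrix valued, and suppose that $I+\widehat K(\zeta)$ is invertible for all $\zeta\in\R$. Then $I+K*$ has an inverse $I+\widetilde K*$ with $\widetilde K\in L^1(\R,\omega\,\dx)$. The matrix case follows from the scalar one by Cramer's rule.

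\begin{proposition}\label{prop/ upper}
For every $\beta\in(0,\beta_*)$ and $m\ge0$,
\[
|W(x)-W[M_\pm]|+\int\la v\ra^m|f(x)-M_\pm|\,\dv\le C_{\beta,m}e^{-\beta|x|^{2/3}}\quad\text{for }\pm x\ge0.
\]
\end{proposition}

\begin{proof}
Fix a sign, and write $M=M_\pm$ and $\omega(x):=\exp(\beta\max\{\pm x,0\}^{2/3})$. Choose $T>T_*$ with $\beta<\frac32T^{-1/3}$, and set
\[
J(z):=\int_\R k_{v_1}(z)e^{-v_1^2/2T}\,\dv_1.
\]
Since $|z|/|v_1|+v_1^2/2T\ge\frac32T^{-1/3}|z|^{2/3}$, there is $\eta>0$ such that
\[
\int_\R\omega J\,\dd z\le\iint|v_1|^{-1}e^{-\eta(|z|/|v_1|+v_1^2/2T)}\,\dd z\,\dv_1<\infty.
\]

\medskip\noindent$\bullet$ (The convolution system) Let $\calG:=\operatorname{span}\{1,v_1,v_1^2,|\ov v|^2\}$. Let $\calP$ and $\Pi$ be the orthogonal projections of $L^2(M\,\dv)$ onto $\calG$ and $\calN$. They involve only moments, so they make sense on every $g$ for which $\la v\ra^2gM$ is integrable. Put
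\[
\varphi(x):=\calP\frac{f(x)-M}M.
\]
Then $\varphi$ is bounded, $\varphi(x)\to0$ as $x\to\pm\infty$, and $|W-W[M]|\le C|\varphi|$. The Gaussian $G[f]$ has the conserved moments of $f$, and its traceless stress is $b$ times that of $f$. Hence
\[
G[f]=M(1+\calA\varphi)+N,\quad\calA:=\Pi+b(\calP-\Pi),
\]
where $N$ is of second order. On the segment joining $W[M]$ to $W(y)$ we have $T_1\le T_*<T$. Taylor's formula therefore gives, for every $n$,
\bq\label{eq/ taylor}
\int\la v\ra^n|G_{W(y)}-M|\,\dd\ov v\le C_n|\varphi(y)|e^{-v_1^2/2T},\quad\int\la v\ra^n|N(y)|\,\dd\ov v\le C_n|\varphi(y)|^2e^{-v_1^2/2T}.
\eq

The identity $\bF[f]=\bF[M]$ says that $\Pi(v_1(f-M)/M)=0$. Thus $\varphi=(\calP-\Pi v_1)((f-M)/M)$, and \eqref{eq/ mild} becomes
\bq\label{eq/ conv}
\varphi+K*\varphi=q,\quad K(z):=-(\calP-\Pi v_1)k_{v_1}(z)\calA,\quad|K|\le CJ,\quad|q|\le CJ*|\varphi|^2.
\eq

\medskip\noindent$\bullet$ (Invertibility of the symbol) Suppose that $\psi$ belongs to the complexification of $\calG$ and $(I+\widehat K(\zeta))\psi=0$. With $g:=\calA\psi/(1+i\zeta v_1)$, we have
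\[
\psi=\calP g-\Pi v_1g,\quad g+i\zeta v_1g=\calA\psi.
\]
Applying $\Pi$ to both identities gives $(1+i\zeta)\Pi v_1g=0$. Hence $\Pi v_1g=0$ and $\psi=\calP g$. Take the scalar product of the second identity with $g$ in $L^2(M\,\dv)$. Its real part is
\[
\|g\|^2=\|\Pi g\|^2+b\|(\calP-\Pi)g\|^2.
\]
Since $b<1$, it follows that $g=\Pi g$. Now $\Pi v_1g=0$ and Lemma \ref{lem/ ends}(ii) give $g=0$, so $\psi=0$.

\medskip\noindent$\bullet$ (The weighted estimate) The Wiener lemma turns \eqref{eq/ conv} into $\varphi=q+\widetilde K*q$, with $\widetilde K\in L^1(\R,\omega\,\dx)$. The bounded weights $\omega_n:=\min\{\omega,n\}$ satisfy $\omega_n(x)\le\omega(x-y)\omega_n(y)$. Consequently, for every $Y>0$,
\[
\|\omega_n\varphi\|_{L^\infty}\le C\|\omega_n|\varphi|^2\|_{L^\infty}\le C\sup_{\pm y\ge Y}|\varphi(y)|\,\|\omega_n\varphi\|_{L^\infty}+C_Y,
\]
with constants independent of $n$. For large $Y$ the first term on the right is absorbed. Letting $n\to\infty$ shows that $\omega\varphi$ is bounded. Finally, \eqref{eq/ mild} and \eqref{eq/ taylor} give
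\[
\int\la v\ra^m|f-M|\,\dv\le C_mJ*|\varphi|\le\frac{C_m}\omega.\qedhere
\]
\end{proof}

\subsection{The upstream precursor}

\begin{proof}[Proof of Theorem \ref{thm2}]
Proposition \ref{prop/ upper} gives \eqref{eq/ down} and the upper bound in \eqref{eq/ up}. It remains to prove the lower bound for $m=0$.

Recall that $T_*\ge\theta_+>\theta_-$. Fix $T'\in(\theta_-,T_*)$ and a bounded interval $I_0$ on which $T_1\ge T'$. For large negative $x$, let
\[
V:=(T_*|x|)^{\frac13},\quad v_1\in[-V-1,-V].
\]
Let $\gamma_-$ denote the integral of $M_-$ in $\ov v$. By \eqref{eq/ mild},
\bq\label{eq/ split}
\int(f(x)-M_-)\,\dd\ov v=\frac{e^{-|x|/|v_1|}}{|v_1|}\int_x^\infty e^{-y/|v_1|}\big(\gamma_y(v_1)-\gamma_-(v_1)\big)\,\dy.
\eq
We have $\gamma_-(v_1)\le Ce^{-V^2/2\theta_-}$, whereas $\gamma_y(v_1)\ge ce^{-V^2/2T'-CV}$ for $y\in I_0$. For large $|x|$, the interval $I_0$ therefore contributes at least $ce^{-V^2/2T'-CV}$ to the last integral.

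We next bound the negative contributions. For every $y$,
\[
(\gamma_--\gamma_y)_+\le\gamma_-\Big|\log\frac{\gamma_-}{\gamma_y}\Big|\le CV^2|W(y)-W_-|e^{-V^2/2\theta_-}.
\]
For $x\le y\le0$ we have $|y|/|v_1|\le T_*^{-1/3}|y|^{2/3}$. Since $T_*^{-1/3}<\beta_*$, Proposition \ref{prop/ upper} shows that
\[
\int_x^\infty e^{-y/|v_1|}|W(y)-W_-|\,\dy\le CV.
\]
The negative contributions are thus at most $CV^3e^{-V^2/2\theta_-}$. They are negligible because $T'>\theta_-$. Integrating \eqref{eq/ split} over $v_1\in[-V-1,-V]$, we find
\[
\int|f(x)-M_-|\,\dv\ge\frac cV\exp\Big(-\frac{|x|}V-\frac{V^2}{2T'}-CV\Big).
\]
Hence
\[
\liminf_{x\to-\infty}|x|^{-\frac23}\log\int|f(x)-M_-|\,\dv\ge-T_*^{-\frac13}-\frac{T_*^{2/3}}{2T'}.
\]
The right-hand side tends to $-\beta_*$ as $T'\uparrow T_*$, and \eqref{eq/ up} follows.
\end{proof}

\appendix

\section{The entropy production}\label{app/ ent}

The $H$-theorem for the ellipsoidal model is due to Andries, Le Tallec, Perlat, and Perthame \cite{ALPP00}. Lower bounds of the form \eqref{eq/ coerc} were obtained by Yun \cite{Yun16} and, for the endpoint $b=-\frac12$, by Kim, Lee, and Yun \cite{KLY22}. We include a short proof for completeness.

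\begin{lemma}\label{lem/ ent}
Let $b\in[-\frac12,1)$, and let $f=f(v)$ be invariant under rotations of $\ov v$ and satisfy \eqref{eq/ gauss}. Then
\[
D[f]\ge\big(1-\max\{b,\tfrac23\}\big)\int h(f|M[f])\,\dv.
\]
\end{lemma}

\begin{proof}
For a positive matrix $B$ of trace $3\theta$, let $\Delta(B):=\log(\theta^3/\det B)$. This function is convex and nonnegative, and it vanishes at $\theta I$. The Gaussian with density $\rho$, mean $ue_1$, and covariance $B$ has entropy $\frac\rho2\Delta(B)$ relative to $M[f]$. Let $\Theta:=\operatorname{diag}(\theta_1,\theta_2,\theta_2)$ and $B_b:=(1-b)\theta I+b\Theta$.

Since $\int G[f]\log(G[f]/f)\,\dv\ge0$, we have
\[
D[f]\ge\int f\log f\,\dv-\int G[f]\log G[f]\,\dv=\int h(f|M[f])\,\dv-\frac\rho2\Delta(B_b).
\]
Gaussians minimize the entropy at fixed covariance, so $\frac\rho2\Delta(\Theta)\le\int h(f|M[f])\,\dv$. It is therefore enough to show that $\Delta(B_b)\le\max\{b,\frac23\}\Delta(\Theta)$.

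For $b\ge0$ this follows from convexity. If $r,s,t$ are the eigenvalues of $\Theta$, then
\[
\det B_{-1/2}=\frac{(r+s)(s+t)(t+r)}8\ge\frac{(r+s+t)(rs+st+tr)}9\ge\theta(rst)^{\frac23}.
\]
Thus $\Delta(B_{-1/2})\le\frac23\Delta(\Theta)$. For $-\frac12<b<0$, the matrix $B_b$ lies on the segment between $\theta I$ and $B_{-1/2}$, and convexity gives the same bound.
\end{proof}

\end{document}
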